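# A proof of the hyperfocal height zero conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kessar, Linckelmann and Navarro conjectured that all ordinary irreducible characters of the hyperfocal subalgebra of a $p$-block have degree prime to $p$ if and only if the hyperfocal subgroup is abelian. We prove both directions, for all finite groups and all primes.

## 1. Introduction

Let $(\mathbb K,\mathcal O,k)$ be a $p$-modular system with $k$ algebraically closed and $\mathbb K$ large enough, and put $\mathfrak p=J(\mathcal O)$. Let $B$ be a block of $\mathcal OG$ with defect group $P$, fusion system $\mathcal F$ and source algebra $A=iBi$. Put $Q=\mathfrak{hyp}(\mathcal F)$. Puig [Pu] showed that $A=\bigoplus_{u\in P/Q}Du$ for an essentially unique $P$-stable subalgebra $D$, the *hyperfocal subalgebra*. Consider the property

**(H)** every simple $\mathbb K\otimes D$-module has dimension prime to $p$.

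**Theorem A.** *The block $B$ has property* (H) *if and only if $Q$ is abelian.*

This is Conjecture 1.2 of [KLN]. By Clifford theory for $D\subseteq A$, it gives a block version of Itô's theorem on character degrees.

**Corollary B.** *If $Q$ is abelian and $\chi\in\mathrm{Irr}(B)$ has height $h$, then the corresponding simple $\mathbb K\otimes A$-module has length exactly $p^h$ over $\mathbb K\otimes D$. In particular, $p^h$ divides $|P:Q|$.*

**Previous results.** For $Q=P$, Theorem A is Brauer's height zero conjecture (BHZ). This is now a theorem of Kessar–Malle [KM1], Ruhstorfer [Ru1] and Malle–Navarro–Schaeffer Fry–Tiep [MNST]. In [KLN], Theorem A is proved for abelian defect groups, normal defect groups and $p$-solvable groups, and is deduced from BHZ for blocks of principal type and maximal defect. Hu, Zhang and Zhou [HZZ] recently proved the "if" direction when $Q$ is cyclic or a Klein four group. To my knowledge, both directions were open in general.

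**Method.** We use BHZ, but two difficulties prevent a formal deduction from it. First, $D$ need not come from a normal subgroup of $G$. Second, the fusion system of a covered block need not be a subsystem of $\mathcal F$: for $p=3$, a nilpotent block of $2.S_5$ covers a non-nilpotent block of $2.A_5$.

We show that a minimal counterexample satisfies $P=QZ(P)$, and then BHZ applies. The main steps are a Jordan decomposition for an arbitrary group with a component of Lie type (§4), and a character-theoretic test for the defect group of a component to lie in the focal subgroup (§5).

The proof uses the classification of finite simple groups. The facts needed about their blocks and centralisers are stated in §6. For standard block theory see [AKO, Li, Na].

## 2. Hyperfocal subalgebras

Write $(X,e_X)\le(P,e_P)$ for the Brauer pairs determined by $i$. We use two results of Puig [Pu, 1.8, 4.2].

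* If $Q\le T\trianglelefteq P$, there is a $P$-stable unitary subalgebra $A_T$ with $A_T\cap Pi=Ti$ and $A=\bigoplus_{u\in P/T}A_Tu$. It is unique up to $(A^P)^\times$-conjugacy.
* $Q$ has a unique local point on $D=A_Q$.

By [KLN, §3], there is a unit $\kappa$ such that, for all $\chi\in\mathrm{Irr}(B)$,
$$\chi(i)\equiv\kappa\,\chi(1)/|G:P|\pmod{\mathfrak p}.\tag{1}$$

Let $\Lambda=\mathrm{Irr}(P/\mathfrak{foc}(\mathcal F))$, the group of linear characters of $P/Q$. Twisting $A$-modules by $\eta\in\Lambda$ gives the Broué–Puig action on $\mathrm{Irr}(B)$:
$$(\eta*\chi)(uy)=\sum_f\eta(u,f)\,\chi(uyf).\tag{2}$$
Here $y\in C_G(u)$ is $p$-regular, $(u,f)$ runs over the $B$-Brauer elements at $u$, and $\eta(u,f)=\eta(v)$ when $(u,f)$ is conjugate to $(v,e_v)$. In particular, $\chi$ and $\eta*\chi$ agree on $p$-regular elements. Put
$$\Lambda_0=\{\eta\in\Lambda:\ Z(P)\le\ker\eta\}.$$
By a theorem of Brauer, no $\chi\in\mathrm{Irr}(B)$ vanishes on a major subsection. So the stabiliser of $\chi$ in $\Lambda$ lies in $\Lambda_0$.

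**Lemma 2.1.**

(a) *If* (H) *holds, each $\chi$ of positive height is fixed by some $1\ne\eta\in\Lambda_0$.*

(b) *If $\Lambda_0=1$, Theorem A holds for $B$.*

*Proof.* Let $U$ be the $\mathbb K\otimes A$-module of $\chi$. Its restriction to $D$ is $m$ times a sum of $t$ conjugate simple modules. The group $P/Q$ acts on $\mathrm{End}_D(U)$, which has dimension $m^2t$ and fixed space $\mathbb K$. Each linear constituent of this action fixes $\chi$.

In (a), $p$ divides $mt$ by (1), so there is a nontrivial linear constituent.

In (b), $P=QZ(P)$, so all constituents are linear. They lie in $\Lambda_0=1$, whence $mt=1$. Thus (H) says that all characters of $B$ have height zero. By BHZ this means that $P$ is abelian, or equivalently that $Q$ is abelian. ∎

**Lemma 2.2.** *Property* (H) *and the isomorphism type of $Q$ are preserved by*

(a) *Morita equivalences with endopermutation source;*

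(b) *passage to a $G$-stable covered block $b$ of a normal subgroup $N$ of $p$-power index.*

*Moreover,* (c) *Theorem A holds for a block of a central product if it holds for the covered blocks of both factors.*

*Proof.* (a) By [Li, §9.11], we may identify the defect groups and fusion systems of the two blocks so that $A\cong f(\mathrm{End}(V)\otimes A')f$. Here $V$ is an endopermutation module of rank prime to $p$, and $f$ is a full idempotent which is primitive among $P$-fixed ones. By Green's indecomposability theorem, we may choose $f$ in $C=\mathrm{End}(V)\otimes D'$. Uniqueness gives $D\cong fCf$, with simple modules $f(V\otimes W')$.

The group $Q$ has a unique local point on $C$; let $j$ belong to it. Non-local primitive idempotents of $C^Q$ have rank divisible by $p$ on every lattice. Hence both $\dim(V\otimes W')$ and $\dim f(V\otimes W')$ are congruent modulo $p$ to fixed multiples of $\dim j(V\otimes W')$. Both multipliers are prime to $p$, since $D$ and $D'$ each have a simple module of $p'$-dimension.

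(b) The hyperfocal subgroups agree, because $N$ contains all $p'$-elements of $G$. Put $R=P\cap N$ and choose $i\in\mathcal ON$. By uniqueness we may take $i\mathcal ONi=A_R\supseteq D$. By Green's theorem, $b$ has a source idempotent $f\in D^R$, and $fDf$ is a hyperfocal subalgebra of $b$. Now argue as in (a).

(c) Source algebras and their gradings are compatible with direct products and central quotients. So $Q$ is the product of the two hyperfocal subgroups, and the simple $D$-modules below $\chi_1\otimes\chi_2$ are tensor products of those below $\chi_1$ and $\chi_2$. Every $\chi_1$ and every $\chi_2$ occurs in such a product. ∎

**Lemma 2.3.** *Let $p=2$ and let $Z\le Z(G)$ have order at most $2$. Suppose that $B$ is not nilpotent, and that $P/Z$ is nonabelian of order $8$ or semidihedral of order $16$. Then Theorem A holds for $B$.*

*Proof.* Use bars for images modulo $Z$. By Lemma 2.1(b) we may assume that $\bar Q\ne\bar P$, and then $\bar Q$ has index $2$. Let $\eta$ be the character with kernel $\bar Q$. By Brauer and Olsson, $\bar B$ has four characters of height zero [Sa, Ch. 8].

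Suppose $\bar P$ is semidihedral. Then $\bar Q$ is nonabelian, and at least three $\bar{\mathcal F}$-classes lie outside it, two of them consisting of elements of order $8$. So the $(-1)$-eigenspace of $\eta*$ has dimension at least $3$, and $\eta$ moves at least six characters. By Lemma 2.1(a), (H) fails for $\bar B$, hence for $B$.

Otherwise $\bar P=D_8$ and $\bar Q=C_2^2$. The block $\bar B$ has exactly one character of positive height. It has height one and is fixed by $\eta$, so it splits over $\bar D$. Thus $\bar B$ satisfies (H). If $Q\cap Z=1$, then $Q\cong\bar Q$ and $D\cong\bar D$. If not, then $Q=Q_8$, and the simple modules on which $Z$ acts nontrivially have even dimension. ∎

Now let $b$ be a $G$-stable block of $N\trianglelefteq G$ covered by $B$, and put $R=P\cap N$. Choose a maximal $b$-pair $(R,e'_R)$ with $e_Re'_R\neq0$, and write $(X,e'_X)\le(R,e'_R)$. Applying Brauer homomorphisms along normal inclusions shows that $e_Xe'_X\ne0$ for all $X\le R$.

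**Lemma 2.4.** *Suppose that each fully centralised $u\in R$ lies in some $X\le C_R(u)$ for which $(X,e_X)$ is the only $B$-pair covering $(X,e'_X)$. Then every $\eta\in\Lambda$ restricts to a character of $R$ stable under the fusion of $b$. Its action on $\mathrm{Irr}(b)$ commutes with $G$, and $(\eta*\chi)_N=\eta*(\chi_N)$.*

*Proof.* Let $(u,f)$ be a $B$-Brauer element covering $(u,e'_u)$. Then $kC_N(u)e'_u$ is a bimodule summand of $kC_G(u)f$, so $\mathrm{Br}_X(f)e'_X\neq0$. Hence $(\langle u\rangle,f)\le(X,e_X)$, and $f=e_u$. Thus each $b$-Brauer element is covered by a unique $B$-Brauer element. The assertions follow from (2). ∎

## 3. A minimal counterexample

Let $\nu(G)$ be the product of the orders of the nonabelian composition factors of $G$. It does not increase on passing to subgroups. From now on, $(G,B)$ is a counterexample to Theorem A for which
$$\bigl(\nu(G),\ |G:O_{p'}(Z(G))|,\ |G|\bigr)$$
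is lexicographically minimal.

The Fong–Reynolds and Külshammer–Puig equivalences have endopermutation sources [KP; Li, §8.12]. Lemma 2.2 therefore gives the following.

* $B$ covers a unique block $b_N$ of each $N\trianglelefteq G$, and $G=O^p(G)$.
* If $b_N$ is nilpotent, then $N\le O_p(G)Z(G)$.
* $B$ lies over a faithful character of $O_{p'}(Z(G))$.

Let $E$ be the product of the components of $G$. For a component $L$, the block $b_L$ is not nilpotent, so its defect group $R_L=P\cap L$ is not central in $L$. Put $R_E=P\cap E$.

Let $K_0$ be the product of $O_p(G)$ with the group of elements that centralise $O_p(G)$ and normalise every component. Put $P_0=P\cap K_0$. By the Schreier conjecture, $K_0/E$ is solvable. Also $C_G(R_EO_p(G))\le K_0$.

**Lemma 3.1.**

(a) *$PE/E$ is a Sylow $p$-subgroup of $G/E$.*

(b) *$N_G(P_0,e_{P_0})$ induces the same permutation group on the components as $G$ does.*

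(c) *$P=QR_E$.*

*Proof.* Since $C_G(P_0)\le K_0$, the block $B$ is the only one covering $b_{K_0}$. So $P$ maps onto a Sylow subgroup of $G/K_0$, by [Na, 9.17]. By the same theorem, $P$ covers each chief $p$-factor between $E$ and $K_0$. This proves (a). The Frattini argument gives $G=K_0N_G(P_0,e_{P_0})$, which proves (b).

For (c), use bars modulo $E$, and define $N_1$ by $\bar N_1=O_{p'}(\bar K_0)$. Let $R_EO_p(G)\le X\le P$ with $\bar X$ centric in $\bar G$. As $\bar K_0\bar X$ is solvable,
$$O_{p'}(C_{\bar K_0\bar X}(\bar X))\le O_{p'}(\bar K_0\bar X)=\bar N_1.$$
Hence $C_G(X)\le N_1X$. So $(X,e_X)$ is a maximal pair for the unique block of $N_1X$ covering $b_{N_1}$.

The preimage of $N_{\bar G}(\bar X)$ stabilises this block, so it lies in $N_1N_G(X,e_X)$. Therefore $\mathrm{Aut}_{\mathcal F}(X)$ induces all of $\mathrm{Aut}_{\bar G}(\bar X)$. By Alperin's fusion theorem, $\mathfrak{foc}(\mathcal F)$ maps onto $\bar P\cap\bar G'=\bar P$. Since $\mathfrak{foc}(\mathcal F)=QP'$, (c) follows. ∎

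## 4. Reduction to isolated blocks

**Proposition 4.1.** *Suppose that a component $L$ is a central quotient of $\mathbf S^F$, where $\mathbf S$ is simple and simply connected in characteristic $r\ne p$, and $F$ is a Steinberg endomorphism. Then $b_L$ is isolated: its semisimple $p'$-label has connected centraliser in no proper Levi subgroup.*

*Proof.* Suppose not. Let $N$ be the product of the $n$ conjugates of $L$. We construct an equivalence as in Lemma 2.2(a) which lowers $\nu$.

**Step 1: making automorphisms algebraic.** We use restriction of scalars, following Digne and Ruhstorfer [Ru2]. Write $F=F_0^m\gamma$, where $\gamma$ is a graph automorphism and $F_0$ is the Frobenius map over $\mathbb F_r$, or its exceptional square root when there is one. On $\mathbf S^m$ put
$$\tau(x_1,\dots,x_m)=(x_2,\dots,x_m,\gamma x_1).$$
The fixed group of $F_0\tau$ is isomorphic to $\mathbf S^F$, and $\tau$ acts on it as $F_0^{-1}$.

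Put $\mathbf G_0=(\mathbf S^m)^n$, and now write $F$ for the endomorphism induced by $F_0\tau$. By [GLS, §2.5], $\mathrm{Aut}(\mathbf G_0^F)$ acts on $\mathbf G_0$ by algebraic automorphisms commuting with $F$. Hence so does $G$, and $N=\mathbf G_0^F/Z_0$ equivariantly.

This action extends to the regular embedding $\mathbf G=(\mathbf G_0\times\mathbf T)/Z(\mathbf G_0)$. Here $\mathbf T$ is the standard maximal torus, and inner-diagonal automorphisms act trivially on the second factor. Let $N^+\le\mathbf G^F/Z_0$ be such that $\Xi=N^+/N$ is the Hall $p'$-subgroup of $\mathbf G^F/\mathbf G_0^F$.

**Step 2: enlarging $G$.** Form
$$G^+=(N^+\rtimes G)/\{(x,x^{-1}):x\in N\}.$$
It acts affinely on $\Xi=G^+/G$. Let $\mu$ be the group of $|\Xi|$-th roots of unity, and let $\mathcal A=\mu\times\mathrm{Irr}(\Xi)$ be the group of affine functions $\Xi\to\mu$. Put $G^\sharp=\mathcal A\rtimes G^+$.

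Evaluation at $1$ is a character of $\mathcal A$ with stabiliser $\mathcal A\rtimes G$. By Fong–Reynolds, $B$ has the same source algebra as a block $B^\sharp$ of $G^\sharp$. The subgroup $N^\sharp=\mu\times N^+$ is normal in $G^\sharp$, and $a\in\mathrm{Irr}(\Xi)$ acts on it by $x\mapsto a(x)x$.

Let $b$ be a block of $N^\sharp$ covered by $B^\sharp$, and let $G_1$ be its stabiliser. Viewed as a block of $N^+$, it belongs to the series of a non-isolated $p'$-element $s\in\mathbf G^{*F}$. The centraliser of $s$ is connected. Let $\mathbf L$ be dual to the smallest Levi subgroup containing it, and put $L^\sharp=\mu\times(N^+\cap\mathbf L^F/Z_0)$.

**Step 3: the bimodules.** Let $\mathbf P$ be a parabolic subgroup with Levi complement $\mathbf L$, and $Y_{\mathbf P}$ its Deligne–Lusztig variety. By [BR], the bimodule $H_c^{\dim}(Y_{\mathbf P},\mathcal O)e_s^{\mathbf L}$ induces a Morita equivalence between $\mathcal O\mathbf G^Fe_s^{\mathbf G}$ and $\mathcal O\mathbf L^Fe_s^{\mathbf L}$.

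This bimodule is graded by $\mathbf G^F/\mathbf G_0^F$, and both idempotents are supported on $p'$-elements. Take the part with degrees in $\Xi$, form $Z_0$-coinvariants, and multiply by $b$. We obtain a Morita bimodule $M_{\mathbf P}$ between $b$ and a block $c$ of $L^\sharp$.

Let $H$ be the stabiliser of $(\mathbf L,c)$ in $G_1$. The series determines $(\mathbf L,e_s^{\mathbf L})$ up to $N^+$-conjugacy, and $C_{\mathbf G^*}(s)\le\mathbf L^*$. Hence
$$G_1=N^\sharp H,\qquad N^\sharp\cap H=L^\sharp.$$

Each $h\in H$ gives a semilinear isomorphism $t_h:M_{\mathbf P}\to M_{h\mathbf P}$, multiplicatively in $h$. These maps come from transport of structure for $G^+$, and from multiplication by $a(\xi)$ in degree $\xi$ for $a\in\mathrm{Irr}(\Xi)$. So $M_{\mathbf P}$ extends to $(N^\sharp\times L^\sharp)\Delta H_{\mathbf P}$, where $H_{\mathbf P}$ is the stabiliser of $\mathbf P$. Call this the *geometric extension*.

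By [BDR, Theorem 1.3], $M_{\mathbf P}\cong M_{\mathbf P'}$ for any two such parabolics. The isomorphism is built in [BDR, §6] from morphisms of varieties depending only on $(\mathbf G,F,\mathbf L,\mathbf P,\mathbf P')$. It therefore preserves the grading and commutes with $t_h$ for $h\in H_{\mathbf P}\cap H_{\mathbf P'}$.

**Step 4: a stable parabolic.** Let $\Pi\in\mathrm{Syl}_p(H)$. Since $p\nmid|G^\sharp:G|$, we may conjugate all the data so that $\Pi\le G$. We claim that $\Pi$ stabilises some $\mathbf P$. It suffices to show that no root $\alpha$ outside $\mathbf L$ vanishes on all $\Pi$-fixed cocharacters of $Z^\circ(\mathbf L)$. This can be checked on one simple factor, using its stabiliser in $\Pi$.

Lift the action to a $p$-group $\Pi_1$ of automorphisms of the dual root datum fixing $s$. The component group of the centraliser of $s$ in the adjoint group has $p'$-order. So $\Pi_1\cap W$ lies in the Weyl group of $\mathbf L$, and the claim is clear unless $\Pi_1$ induces a graph automorphism.

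In that case, either $p=2$ and the type is $A$, $D$ or $E_6$, or $p=3$ and the type is $D_4$. An isolated $p'$-element of a proper Levi subgroup is then central in it. So the roots of $\mathbf L^*$ are exactly the roots trivial on $s$. If $\alpha$ vanished on the fixed cocharacters, then $\sum_{g\in\Pi_1}g\alpha^\vee$ would lie in the root lattice of $\mathbf L^*$. This gives $\alpha^\vee(s)^{|\Pi_1|}=1$, so $\alpha^\vee(s)=1$, a contradiction.

**Step 5: the source.** Fix a $\Pi$-stable $\mathbf P$. Consider Rickard's complex $C=G\Gamma_c(Y_{\mathbf P},\mathcal O)e_s^{\mathbf L}$ of $p$-permutation modules for $(\mathbf G^F\times\mathbf L^F)\rtimes\Pi$. We apply [BDR, §§3–4] to the reductive group $\mathbf G\rtimes\Pi$.

A Brauer quotient of $C$ vanishes unless it is taken at a conjugate of $\Delta X$, for a $p$-subgroup $X\le\mathbf L^F\rtimes\Pi$. At $\Delta X$ it is the complex of the Deligne–Lusztig variety of $C_{\mathbf G}(X)$, cut by a sum of series that are regular relative to $C^\circ_{\mathbf L}(X)$. By [BR, §11], its cohomology is concentrated in the middle degree.

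Thus every Brauer quotient of $C$ has cohomology in at most one degree. By [Mi, Proposition 3.3], $C^*\otimes C$ is homotopy equivalent to a single $p$-permutation module, first over $k$ and hence over $\mathcal O$. So the cohomology of $C$ has endopermutation sources. The same then holds for the geometric extension of $M_{\mathbf P}$, since $Z_0\times1$ is normal and its Sylow $p$-subgroup acts freely.

**Step 6: extension to $H$.** The module $M_{\mathbf P}$ is $\Delta H$-stable. Its automorphism group is $k^\times\times U$, where $U=1+J(Z(\mathcal OL^\sharp c))$ is uniquely $p'$-divisible. The obstruction to extension vanishes on $\Pi$, so it lies in $H^2(H/L^\sharp,k^\times)$. Hence $M_{\mathbf P}$ extends once $H$ is replaced by a central $p'$-extension $\hat H$.

Over $\Pi$, this extension differs from the geometric one by a class in $H^1(\Pi L^\sharp/L^\sharp,U)$. The last paragraph of Step 3 shows that this class is stable, so it comes from $H/L^\sharp$. After correcting by it, the two extensions agree over $\Pi$.

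By Marcus's theorem [Ma, 3.4], the induced bimodule gives a Morita equivalence between $\mathcal OG_1b$ and a sum of blocks of $\mathcal O\hat H$. It has endopermutation sources by Step 5. Finally $\nu(\hat H)<\nu(G)$, because $\mathbf L$ is proper. This contradicts minimality. ∎

## 5. Two criteria for rigidity

Call a component $L$ *rigid* if $R_L\le\mathfrak{foc}(\mathcal F)$, that is, if every $\eta\in\Lambda$ is trivial on $R_L$. The first criterion is a relative form of the sum-of-squares argument of Isaacs and [KLN].

**Lemma 5.1.** *Suppose that $\Theta\subseteq\mathrm{Irr}(b_L)$ is $N_G(L)$-stable and has the following properties.*

(i) *If a character of $b_L$ agrees on $p$-regular elements with a sum of members of $\Theta$, then all its constituents lie in $\Theta$.*

(ii) *For $\zeta\in\mathrm{Irr}(Z(L)_p)$, the sum of $\theta(1)^2/|L:R_L|^2$ over the $\theta\in\Theta$ above $\zeta$ is a $p$-adic unit exactly when $\zeta=1$.*

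*Then $L$ is rigid. In particular, taking $\Theta=\{1\}$, a component with principal block is rigid.*

*Proof.* Let $N$ be the product of the conjugates of $L$, and put $R=P\cap N$. Let $\Theta_N$ consist of the characters of $b_N$ all of whose tensor factors lie in the conjugates of $\Theta$. By (ii), $\sum_{\Theta_N}\theta(1)^2/|N:R|^2$ is a unit.

Put $\psi=\sum\chi(1)\chi$, summed over the $\chi\in\mathrm{Irr}(B)$ above $\Theta_N$. By (i), $\eta*\psi=\psi$ for all $\eta\in\Lambda$. For $x\in B$ with component $x_N$ in $\mathcal ON$, the regular character gives
$$\psi(x)=|G:N|\sum_{\theta\in\Theta_N}\theta(1)\theta(x_N).$$

By Brauer's formula for the $p$-part of the dimension of a block, every block of a group $Y$ has a projective indecomposable module whose dimension has $p$-part $|Y|_p$. So there is a primitive idempotent $\alpha\in B^R$, associated with $e_R$, whose image in $k[C_G(R)/Z(R)]$ has nonzero coefficient at $1$.

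The local points of $R$ on $b_N$ are conjugate. They correspond to defect zero characters $\xi$ of $C_N(R)/Z(R)$, all of one degree. If $j$ is a source idempotent of $b_N$, then
$$\theta(\alpha_N)\equiv\theta(j)\sum_\xi\xi(\mathrm{Br}_R(\alpha_N))\pmod{\mathfrak p}.$$
The last sum is a unit multiple of the coefficient just mentioned, so it is nonzero.

For $u\in R$ we have $\theta(u\alpha_N)\equiv\theta(\alpha_N)$, since $u$ is a $p$-element commuting with $\alpha_N$. With (1), this shows that $\psi(u\alpha)/|G:R|$ is a unit. But (2) gives $\psi(u\alpha)=\eta(u)\psi(u\alpha)$. Hence $\eta(u)=1$. ∎

For the second criterion, put $S=L/Z(L)$ and $R=R_L$, and use bars for images in $S$. Let $\mathcal F_L$ be the fusion system of $b_L$, with pairs $(X,e'_X)$ chosen as before Lemma 2.4.

**Lemma 5.2.** *Let $X\le R$ be noncentral in $L$.*

(a) *If $g\in N_L(X)$ centralises all $p'$-elements of $C_G(X)$, then $[X,g]\le\mathfrak{foc}(\mathcal F)$.*

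(b) *If all $p'$-elements of $C_G(X)$ induce inner automorphisms of $L$, then $\mathrm{Aut}_{\mathcal F_L}(X)\le\mathrm{Aut}_{\mathcal F}(X)$.*

(c) *Suppose that $Z(L)_p\le R'$ and that $\bar R$ is a Sylow subgroup of a perfect group $M\le S$. Suppose that for each centric radical subgroup of $M$ in $\bar R$, with preimage $Y\le R$, all $p'$-elements of $C_G(Y)$ centralise $M$. Then $L$ is rigid.*

*Proof.* Block idempotents are supported on $p'$-elements. In (a), $g$ therefore fixes $e_X$.

In (b), $e_X$ is the unique block covering some block $e'_Xe''$ of $C_L(X)C_G(L)$. The group $N_L(X,e'_X)$ fixes that block, so it fixes $e_X$.

In (c), the elements in question centralise the derived subgroup of the preimage of $M$. Apply (a) and Alperin's fusion theorem in this perfect group. ∎

## 6. The components

**Proposition 6.1.** *Each component $L$ is rigid or is of one of the following types.*

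(I) *$p$ is odd and $R$ is abelian. The image $O_L$ of $N_G(L)$ in $\mathrm{Out}(L)$ is $p$-nilpotent with cyclic Sylow $p$-subgroups, and is a $p'$-group if $Z(L)_p\ne1$.*

(II) *$p=2$, $\mathrm{Out}(L)$ is a $2$-group and $|Z(L)_2|\le2$. Moreover, either*

* (IIa) *$\bar R$ is nonabelian of order $8$ or semidihedral of order $16$, or*
* (IIb) *$\bar R$ is abelian and $R=\mathfrak{hyp}(\mathcal F_L)Z(L)_2$.*

The proof occupies this section. By Lemma 5.1 we may assume that $b_L$ is not principal.

### 6.1 Defining characteristic and alternating groups

Suppose $S$ is of Lie type in characteristic $p$. Then $R$ is a Sylow subgroup, by Humphreys' theorem. Lemma 5.2(c) applies with $M=S$, by the Borel–Tits theorem [GLS, §3.1].

Let $S=A_n$. Then $\bar R$ is a Sylow subgroup of $A_{pw}$, where $w$ is the weight; for spin blocks see [Ca].

Suppose $p$ is odd. If $R$ is abelian, $L$ has type (I). Otherwise take $M=A_{pw}$. A centric subgroup of $M$ has no fixed points and no two isomorphic orbits on the $pw$ letters, so its centraliser in $S_{pw}$ is a $p$-group. Hence Lemma 5.2(c) applies.

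Suppose $p=2$. If $n\le7$, then $L$ has type (II). Otherwise, the relevant block of $S_n$ has the fusion system of $S_{2w}$, with $w\geq2$ [AKO, Part IV]. So its hyperfocal subgroup is $\bar R$. Also $Z(L)\le R'$. Lemmas 2.2(b) and 5.2(b) show that $L$ is rigid.

### 6.2 Non-defining characteristic

Let $L$ be as in Proposition 4.1, so that $b_L$ is isolated. If $p$ is odd and $R$ is abelian, then $L$ has type (I), unless $p$ divides $|Z(\mathbf S^F)|$, or $p=3$ and the type is untwisted $D_4$. We prove rigidity in all remaining cases.

For Suzuki and Ree groups, and for classical groups with $p=2$, the remaining isolated blocks are principal. So let $F$ be a Frobenius map over $\mathbb F_q$. Take a regular embedding $\mathbf S\le\tilde{\mathbf S}$ and a block $\tilde b$ above $b_L$, with label $s$. Put $\mathbf C=C_{\tilde{\mathbf S}^*}(s)$.

By Jordan decomposition, the characters of $\tilde b$ have the form $\chi_{t,\psi}$. Here $t\in\mathbf C^F$ is a $p$-element, and $\psi$ is a unipotent character of $\mathbf C_t^F$, where $\mathbf C_t=C_{\mathbf C}(t)$. As $s$ is isolated, $\mathbf C_t=\mathbf C$ only if $t$ is central in $\tilde{\mathbf S}^*$.

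We use degree polynomials $\mathrm{Deg}\,\theta$ [GM, §2.3]. They are additive in $\theta$, depend only on the values of $\theta$ at unipotent elements, and have positive leading coefficient. They are invariant under automorphisms and under restriction to $\mathbf S^F$. Put
$$\delta(\theta)=\text{rank}+\#\{\text{positive roots}\}-\deg\mathrm{Deg}\,\theta.$$
Jordan decomposition preserves $\delta$ and defects. We also order characters by comparing $\mathrm{Deg}\,\theta(x)/\theta(1)$ for large $x$. Minimal characters have maximal $\delta$.

**Claim.** *There is a set $\tilde\Theta\subseteq\mathrm{Irr}(\tilde b)$, either of the form $\{\delta\ge\delta_0\}$ or consisting of all minimal characters, with the following property. Its height zero members are the $\chi_{t,\psi}$ with $t$ central and $\psi\in\Psi$, where $\Psi$ consists of characters of one degree and $p\nmid|\Psi|$.*

Assume the Claim, and let $\Theta$ be the set of characters of $b_L$ below $\tilde\Theta$. Unipotent elements are $p$-regular, so positivity of leading coefficients and additivity give Lemma 5.1(i).

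The linear characters of $p$-power order act freely on the height zero members of $\tilde\Theta$. By Clifford theory, the block of $\mathbf S^F$ is therefore stable under diagonal $p$-automorphisms. The constituents of these members are trivial on $Z(L)_p$, and they contribute a unit to the sum in Lemma 5.1(ii). Since restriction to $\mathbf S^F$ is multiplicity free, every other member of $\Theta$ has positive height or is moved by a diagonal $p$-automorphism. These contribute $0$ modulo $p$. So $L$ is rigid.

It remains to prove the Claim. If $\tilde b$ contains the semisimple character $\chi_{1,1}$, then this character has height zero. In that case $\delta(\chi_{t,\psi})$ is maximal exactly when $t$ is central and $\psi=1$, and the Claim holds. In general we can maximise $\delta$ separately on each rational factor of $\mathbf C$.

**Classical types, $p$ odd.** We use the following description [FS; CE1; CE2; KM2, Theorem 1]. On each factor, the block is specified by a partition or symbol $\kappa$ which is a core for hooks, or for cohooks, of a fixed length $d$. The group $\mathbf C_t$ has linear or unitary factors over extensions of degree divisible by $d$, and one classical factor. The label of $\psi$ on that factor has core $\kappa$.

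For a partition, $\delta$ is the sum of the column indices of its boxes. So for central $t$, the unique maximum arises by adding all $w$ hooks to the first row of $\kappa$.

For a symbol with entries $z_1\ge\dots\ge z_m$, the degree formula gives
$$\delta=\sum_a z_a(z_a+1)-\sum_{a<b}\max(z_a,z_b)+\mathrm{const}(m).$$
Let $h(y)=2y-\#\{a:z_a<y\}$, the number of holes below $y$. Moving an entry from $x$ to $x+d$ increases $\delta$ by
$$\sum_{y=x+1}^{x+d}(h(y)+1).$$
The function $h$ is nondecreasing, and it increases strictly past the hole at $x+d$. So this gain is greatest exactly for $x=z_1$. For central $t$ there are thus one or two maximisers, obtained by repeatedly moving a largest entry of $\kappa$. If there are two, they have the same entries, so their degree polynomials have the same leading coefficient.

Now let $t$ be noncentral on this factor, and let its linear and unitary factors have total rank $l>0$. They contribute at most $l(l+1)/2$ to $\delta$. We compare this with lengthening the first row, or raising the largest entry, by $l$.

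* For partitions we may assume $d\ge2$, as otherwise the block is principal. The bound is then strict, while lengthening the first row gains at least $l(l+1)/2$.
* For symbols, raising the largest entry gains at least $l^2$, with equality only for the empty symbol of type $D$. A tie would force the factor to be $D_1$, which is excluded since $s$ is isolated.

So all maximisers have $t$ central. Their hooks or cohooks contributing to the defect have lengths $d,2d,\dots,wd$, so they have height zero. There are at most two classical factors. Hence the minimal characters give a set $\Psi$ of size $1$, $2$ or $4$, of constant degree.

**Exceptional types.** Let $e$ be the order of $q$ modulo $p$, or modulo $4$ if $p=2$. Assume $\chi_{1,1}\notin\tilde b$. The classification of isolated blocks [CE2, En, KM1, KM2] gives the following in our cases.

* We have $e\in\{1,2\}$.
* The block is labelled by an $e$-cuspidal pair $(\mathbf L,\lambda_0)$ of quasi-central defect, and $Z(\mathbf L)^F_p$ together with the block of $\lambda_0$ is a $\tilde b$-Brauer pair.
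* If $(\mathbf M,\lambda)$ is the corresponding unipotent pair of $\mathbf C$, with relative Weyl group $W$, then the defect groups have order $|Z(\mathbf M)^F|_p|W|_p$.
* If $p=2$, then $\mathbf M$ has semisimple type $E_6$, and $\mathbf C$ has type $E_7$, $E_8$ or $E_6A_2$.

By (1), a height zero character has a nonzero iterated generalised decomposition number at this Brauer pair. Decomposition maps commute with Lusztig restriction. So the character occurs in $R_{\mathbf L}^{\tilde{\mathbf S}}$ of a character in the block of $\lambda_0$. By the compatibility of Lusztig induction with Jordan decomposition [GM, §4.7; KM2], it is some $\chi_{t,\psi}$ with $t\in Z(\mathbf M)^F_p$ and $\psi$ in the series of $(\mathbf M,\lambda)$ in $\mathbf C_t$. The known ambiguities of labelling in $E_8$ do not affect degree polynomials. We treat $q=2$ at the end.

On a factor where the series contains the trivial character, argue as for $\chi_{1,1}$. On the other factors, use Harish-Chandra theory if $e=1$, and its Ennola dual if $e=2$ [BMM]. The character labelled by $\phi\in\mathrm{Irr}(W)$ has
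$$\delta=\delta(\lambda)+\deg S_\phi,$$
where $S_\phi$ is a Schur element of an Iwahori–Hecke algebra with positive weights $m_\alpha$. The weight $m_\alpha$ depends only on the minimal $e$-split Levi subgroup $\mathbf M_\alpha>\mathbf M$ attached to the reflection $\alpha$.

We have $\deg S_\phi\le\sum_\alpha m_\alpha$, summed over all reflections, with equality only for the index character. The Schur element of that character is the Poincaré polynomial, whose value has $p$-part $|W|_p$. So the index character has height zero.

Suppose that $\alpha$ occurs in the relative Weyl group of $\mathbf C_t$. Then $\mathbf M_\alpha\le\mathbf C_t$. For $p$ odd, this holds because $t\in Z^\circ(\mathbf M)$ and $t^2=t\cdot\alpha(t)$ is central in $\mathbf M_\alpha$. For $p=2$, it holds because no connected reductive group lies properly between $E_6T_1$ and $E_7$, or between $E_6T_1$ and $E_6A_1$.

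So the bound for $\mathbf C_t$ is a partial sum of the same weights. The groups $\mathbf M_\alpha$ generate the factor, so the bound is strictly smaller unless $t$ centralises it. The Claim follows with $|\Psi|=1$.

Finally let $q=2$, where the Mackey formula is not known in general. Only $s=1$, $p=3$ and $\mathbf M$ of type $D_4$ arise. The compatibility used above is immediate if $\mathbf C_t$ is a Levi subgroup. The only other case is $\mathbf C_t=E_6A_2$ in $E_8$. There every character has $\delta\le47$, whereas the index character has $\delta=71$. This proves the Claim.

### 6.3 Sporadic groups and exceptional covers

The remaining $L$ cover sporadic groups or the Tits group, or are exceptional covers in characteristic different from $p$. A group has *characteristic $p$* if its generalised Fitting subgroup is a $p$-group. Brauer's extended first main theorem gives:

(∗) If $C_S(\bar R)$ is a $p$-group, then $R$ is a Sylow subgroup of $L$. This applies whenever an element of $Z(\bar R)$ has centraliser of characteristic $p$.

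We use three finite facts. The first is read from the centralisers of elements of prime order in [At] and [GLS, Tables 5.3]. The other two follow from the same centralisers, their blocks and (∗). For sporadic simple groups, (T3) is Landrock's theorem [La].

**(T1)** Let $p$ be odd, and let $z\in S$ of order $p$ lie in the derived subgroup of a Sylow $p$-subgroup of $C_S(z)$. Then either $C_Y(z)$ has characteristic $p$ whenever $S\le Y\le\mathrm{Aut}(S)$ and $p\nmid|Y:S|$, or $p=3$ and $C_S(z)$ has a normal subgroup $J\ni z$ of index at most $2$, as follows.

| Case | $J$ | $S$, respectively |
|---|---|---|
| 1 | $3.A_6$; $3.A_7$; $6.M_{22}$; $3.L_3(4)$ | $M_{24},J_2,Ru$; $He$; $J_4$; $G_2(4)$ |
| 2 | $3.U_4(3)$; $3^2.U_4(3)$ | $Suz$; $Co_1$ |
| 3 | $3.McL$; $3.Suz$; $3.Fi_{24}'$ | $Ly$; $Co_1$; the Monster |

**(T2)** If $p=3$ divides $|Z(L)|$, the block is non-principal, and $\bar R$ is abelian, then $|\bar R|\le9$.

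**(T3)** If $p=2$ and the block is neither principal nor nilpotent, then one of the following holds.

1. $3$ divides $|Z(L)|$ and $R$ is a Sylow subgroup.
2. $S=Ly$, and $R$ is a defect group of a corresponding block of weight $4$ of the involution centraliser $2.A_{11}$.
3. $|Z(L)_2|\le2$, and $\bar R$ is $C_2^2$, nonabelian of order $8$, or semidihedral of order $16$.
4. $S=Co_3$ and $R=C_2^3$, with inertial quotient of order $21$.

**The case $p=2$.** Here $\mathrm{Out}(L)$ is a $2$-group. Cases 3 and 4 of (T3) have type (II). Case 2 is rigid, by §6.1 and Lemma 5.2(b). In case 1, apply Lemma 5.2(c) with the following perfect maximal subgroup $M$ of odd index.

| $S$ | $M$ | $S$ | $M$ |
|---|---|---|---|
| $M_{22}$ | $2^4{:}A_6$ | $Fi_{22}$ | $2^{10}{:}M_{22}$ |
| $J_3$ | $2^{1+4}{:}A_5$ | $Fi_{24}'$ | $2^{11}.M_{24}$ |
| $McL$ | $2^4{:}A_7$ | $U_4(3)$ | $2^4{:}A_6$ |
| $Suz$ | $2^{1+6}.U_4(2)$ | $O_7(3)$ | $2^6{:}A_7$ |
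| $O'N$ | $4^3.L_3(2)$ | $G_2(3)$ | $2^3.L_3(2)$ |

**The case $p$ odd.** The group $O_L$ is a $2$-group. Indeed, $G$ centralises the cyclic group $Z(L)_{p'}$, and an outer automorphism of order $3$ preserves no nontrivial cyclic quotient of an exceptional multiplier. So $L$ has type (I) if $R$ is abelian. Assume that $R$ is nonabelian.

We first record an argument. Suppose that $R$ has order $27$ and is a Sylow subgroup of a cover $\hat J$ of $A_6$, $A_7$, $M_{22}$ or $L_3(4)$. Suppose that $C_G(R)$ normalises $\hat J$ and centralises its centre. Then $N_{\hat J}(R)/Z(\hat J)$ is $3^2{:}4$ in the first two cases and $3^2{:}Q_8$ in the others.

A $3'$-element $c\in C_G(R)$ centralises this quotient, so $x\mapsto[x,c]$ is a homomorphism from it to $Z(\hat J)$. This homomorphism kills the involution inverting $3^2$: in the first two cases $|Z(\hat J)_2|\le2$, and in the others the involution is a commutator. By Lemma 5.2(a), $L$ is rigid.

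Suppose now that $\bar R$ is abelian. By (T2), $|R|=27$. If $S=L_3(4)$, use the argument just given. Otherwise the outer involutions invert $Z(L)_3$, so Lemma 5.2(b) applies to $X=R$. The inertial quotient is a nontrivial $3'$-subgroup of $SL_2(3)$, so it contains $-1$. Hence $L$ is rigid.

Finally, suppose that $\bar R$ is nonabelian. Apply (T1) to an element $z\in Z(\bar R)\cap\bar R'$ of order $p$.

* In the characteristic $p$ case, $R$ is a Sylow subgroup by (∗). Every centric subgroup of $\bar R$ contains $z$, so Lemma 5.2(c) applies with $M=S$.
* In case 1, use the argument recorded above.
* In case 2, $\bar R$ is a Sylow subgroup of $J$. By Borel–Tits, Lemma 5.2(c) applies with $M=J$.
* In case 3, $R$ is a defect group of a corresponding block of a cover of $J$. This block is not nilpotent, since nilpotent blocks of quasisimple groups have abelian defect groups [AE]. The cases already treated, applied within this cover, show that its focal subgroup is $R$. Since $C_S(z)=J$ and $\mathrm{Out}(S)=1$, Lemma 5.2(b) shows that $L$ is rigid.

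This proves Proposition 6.1. ∎

## 7. Proof of Theorem A

Since $B$ is a counterexample, either (H) holds or $Q$ is abelian. By Lemma 2.1(b), $\Lambda_0\ne1$.

Call a component $L$ *active* if some $\eta\in\Lambda_0$ is nontrivial on $R_L$. By Lemma 3.1, active components exist and are permuted by $G$. They have type (I) or (II). Let $N$ be their product, and put $R=P\cap N$. We write $L_1,\dots,L_n$ for an orbit of active components, and put $R_j=P\cap L_j$ and $Z_j=Z(L_j)_p$.

**Lemma 7.1.** *If $Q$ is abelian and $n>1$, then $P$ normalises each $L_j$ and centralises each $R_j/Z_j$, and $p\nmid n$.*

*Proof.* Put $Y=O^p(\mathrm{Aut}_{\mathcal F}(P_0))$. This group is transitive on the orbit, by Lemma 3.1(b) and $G=O^p(G)$. For $u\in R_1\setminus Z_1$ and $y\in Y$ moving $1$ to $j\neq1$, the element $u^{-1}u^y$ lies in $Q$. Modulo the centre, its support is $\{1,j\}$.

Suppose that $x\in Q$ moves $1$ to $l\ne1$. Then $n\ge3$, since $G=O^p(G)$. Choosing $j\ne1,l$ gives an element of $Q$ not centralised by $x$, a contradiction.

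So $Q$ normalises every $L_j$. The elements $u^{-1}u^y$ show that $R_1/Z_1$ is abelian and centralised by $Q$. Now apply Lemma 3.1(a),(c). ∎

When (H) holds, we shall contradict Lemma 2.1(a). As in [MNST], we produce positive height by choosing different characters on different components. We use the following consequence of Lemma 3.1(a).

(∗∗) Let $\theta$ lie in the covered block of $N$, or of a normal subgroup containing $E$. If $\theta$ has positive height, or its $G$-orbit has length divisible by $p$, then every $\chi\in\mathrm{Irr}(B)$ above $\theta$ has positive height.

We also use the theorem of Okuyama and Tsushima [OT] that a non-nilpotent block has two irreducible characters of different degrees.

### 7.1 The case $p$ odd

Here $R$ is abelian. Let $(R,e)$ be a maximal $b_N$-pair, and put $K=N\,C_G(R,e)$. By the Frattini argument $K\trianglelefteq G$, and clearly $E\le K$.

Put $P_K=P\cap K$. Choose $b_K$-pairs $(X,e'_X)$ as in §2, with fusion system $\mathcal F_K$. We may take $e$ to be covered by $e'_R$. Since $N_K(R,e)$ acts on $R$ as a $p'$-group, we have $R\le Z(P_K)$.

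For $R\le X\le P_K$, the stabiliser of $e'_X$ in $C_G(X)$ fixes $e$, so it equals $C_K(X)$. Hence $e'_X$ has a unique covering block. Lemma 2.4 therefore applies to $K$, with $X=\langle u\rangle R$.

Put $T=N_G(P_K,e'_{P_K})$. Then $G=KT$. The image of $T$ in $\mathrm{Aut}(R)$ lies in $\mathrm{Aut}_{\mathcal F}(R)$ and contains $\mathrm{Aut}_P(R)$. Let $T_j$ be the group induced on $R_j$ by $N_T(L_j)$. It is $p$-nilpotent, by (I). Put
$$V_j=C_{R_j}(O_{p'}(T_j)),$$
and let $V$ be the product of these groups over all active components. By coprime action, each $\eta\in\Lambda$ that is nontrivial on $R_j$ is nontrivial on $V_j$. In particular, $\Lambda_0$ embeds in $\mathrm{Irr}(V)$.

Suppose that $p\nmid n$ and that $T_1$ centralises $V_1$. For $v\in V_1$, the product of its $n$ translates is $T$-fixed, so it lies in $Z(P)$. Hence $\eta(v)^n=1$ for all $\eta\in\Lambda_0$, and the orbit is not active. So every active orbit satisfies one of:

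(a) $T_1$ acts nontrivially on $V_1$;

(b) $p\mid n$ and $V_1\not\le Z_1$;

(c) $p\mid n$ and $V_1\le Z_1$.

In case (a), $p$ divides $|T_1|$, and hence $|O_{L_1}|$. Then $Z_1=1$ by (I), and $n>1$ because $G=O^p(G)$. If $Q$ is abelian, Lemma 7.1 excludes all three cases. So (H) holds.

**Suppose some orbit satisfies (a) or (b).** Choose a nontrivial character $\mu_1$ of $V_1/(V_1\cap Z_1)$, not fixed by $T_1$ in case (a). Let $\mu\in\mathrm{Irr}(V)$ equal $\mu_1$ on $V_1$ and be trivial on all other factors. Its $T$-orbit has length divisible by $p$.

We show that every character of $V/(V\cap Z(N))$ extends to an $\mathcal F_K$-stable linear character of $P_K$. The subgroup $R$ is strongly closed and central in $P_K$, and $T\cap K$ acts on $R_j$ through $O_{p'}(T_j)$. So $V$ is central in $\mathcal F_K$. Transfer [DGPS] then gives
$$V\cap\mathfrak{foc}(\mathcal F_K)=V\cap P_K'.$$
The image of $P_K$ in $\mathrm{Aut}(L_j)$ is cyclic modulo its central subgroup $R_j/Z_j$, so it is abelian. Thus $V\cap P_K'\le Z(N)$, as required.

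Let $i_K$ be a source idempotent of $b_K$. For $\theta\in\mathrm{Irr}(b_K)$ of height zero, let $c(\theta)\in\mathrm{Irr}(V)$ be the unique $\theta(i_K)$-th root of the determinant of $V$ on the corresponding source algebra module. The map $c$ is $T$-equivariant, and $c(\sigma*\theta)=\sigma|_V\,c(\theta)$ for each stable linear character $\sigma$. Start from a height zero character trivial on $Z(N)_p$ and twist it. This gives $\theta$ with $c(\theta)=\mu$.

Take $\chi\in\mathrm{Irr}(B)$ above $\theta$. By (∗∗) and Lemma 2.1(a), it is fixed by some $1\ne\eta\in\Lambda_0$. By Lemma 2.4, $\eta*\theta=\theta^x$ for some $x\in T$. Hence
$$\eta|_V=\mu^{-1}\mu^x.$$
The left side is nontrivial and $T$-invariant. The right side is supported on at most two components. Since $n>1$, this forces $n=2$ and $\mu_1=\eta^{-1}|_{V_1}$. But then $\mu_1$ is $T_1$-fixed and $p\nmid n$, which excludes both (a) and (b).

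**Suppose every active orbit satisfies (c).** Then $V\le Z(N)$. Choose $\theta\in\mathrm{Irr}(b_N)$ trivial on $Z(N)_p$, whose factors on one orbit have degrees $d_1,d_2,\dots,d_2$ with $d_1\ne d_2$. Its $G$-orbit has length divisible by $n$.

Any $\chi$ above $\theta$ has positive height and is trivial on $V$. For $1\ne\eta\in\Lambda_0$, the character $\eta*\chi$ is not trivial on $V$. This contradicts Lemma 2.1(a).

### 7.2 The case $p=2$

If $n=1$, then $G=L_1C_G(L_1)$, because $G=O^2(G)$. Theorem A holds for $b_{L_1}$ by Lemma 2.3 or Lemma 2.1(b), and for $C_G(L_1)$ by minimality. This contradicts Lemma 2.2(c). Also $n\ne2$, again because $G=O^2(G)$. So every active orbit has $n\ge3$.

Suppose that an orbit has type (IIb) and $n$ is odd. The product of the generators of the $Z_j$ is central in $G$. So each $\eta\in\Lambda_0$ is trivial on $Z_1$, and then on $R_1$ by Lemma 5.2(b). Thus an active orbit has type (IIa) or has even length. By Lemma 7.1, $Q$ is not abelian. So (H) holds.

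Lemma 2.4 applies to $N$, with $X=C_R(u)$. Indeed, $X$ contains a noncentral element of each component of $N$. So the odd order elements of $C_G(X)$ lie in $C_N(X)C_G(N)$, and $B$ covers only one block of $C_G(N)$.

For each active orbit, choose $\theta_0\in\mathrm{Irr}(b_{L_1})$ of height zero, trivial on $Z_1$, whose $N_G(L_1)$-orbit $\Omega_1$ has odd length. Such a character exists by [Na, 9.18], applied modulo $Z_1$. Let $\Omega_j$ be the conjugate set for $L_j$.

Form a character of $N$ with each factor in the corresponding $\Omega_j$. Then replace one factor, in one orbit, by another character trivial on $Z_1$. Take the new factor to have positive height in type (IIa), and to have a different degree otherwise. Call the result $\theta$. Either $\theta$ has positive height, or its $G$-orbit has even length.

By (∗∗) and Lemmas 2.1(a) and 2.4, there is $1\ne\eta\in\Lambda_0$ such that $\eta*\theta$ is $G$-conjugate to $\theta$. Since $n\ge3$, every active orbit has a position $j$ at which the factors of both $\theta$ and $\eta*\theta$ lie in $\Omega_j$.

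The action of $\eta|_{R_j}$ commutes with $N_G(L_j)$, so it preserves $\Omega_j$. The $2$-group generated by $\eta|_{R_j}$ acts freely on height zero characters [KLN, §3], and $|\Omega_j|$ is odd. Hence $\eta|_{R_j}=1$.

This holds for every active orbit, so $\eta$ is trivial on $R_E$. By Lemma 3.1(c), $\eta=1$. This contradiction proves Theorem A. ∎

## References

[AE] J. An, C. Eaton, Nilpotent blocks of quasisimple groups for odd primes, *J. reine angew. Math.* 656 (2011).

[AKO] M. Aschbacher, R. Kessar, B. Oliver, *Fusion Systems in Algebra and Topology*, Cambridge, 2011.

[At] J. Conway et al., *Atlas of Finite Groups*, Oxford, 1985.

[BDR] C. Bonnafé, J.-F. Dat, R. Rouquier, Derived categories and Deligne–Lusztig varieties II, *Ann. of Math.* 185 (2017).

[BMM] M. Broué, G. Malle, J. Michel, Generic blocks of finite reductive groups, *Astérisque* 212 (1993).

[BR] C. Bonnafé, R. Rouquier, Catégories dérivées et variétés de Deligne–Lusztig, *Publ. Math. IHÉS* 97 (2003).

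[Ca] M. Cabanes, Local structure of the $p$-blocks of $\tilde S_n$, *Math. Z.* 198 (1988).

[CE1] M. Cabanes, M. Enguehard, On unipotent blocks and their ordinary characters, *Invent. Math.* 117 (1994).

[CE2] M. Cabanes, M. Enguehard, On blocks of finite reductive groups and twisted induction, *Adv. Math.* 145 (1999).

[DGPS] A. Díaz, A. Glesser, S. Park, R. Stancu, Tate's and Yoshida's theorems on control of transfer for fusion systems, *J. London Math. Soc.* 84 (2011).

[En] M. Enguehard, Sur les $l$-blocs unipotents des groupes réductifs finis quand $l$ est mauvais, *J. Algebra* 230 (2000).

[FS] P. Fong, B. Srinivasan, The blocks of finite general linear and unitary groups, *Invent. Math.* 69 (1982); The blocks of finite classical groups, *J. reine angew. Math.* 396 (1989).

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.

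[GM] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge, 2020.

[HZZ] X. Hu, K. Zhang, Y. Zhou, Hyperfocal subalgebras of hyperfocal abelian Frobenius blocks, arXiv:2602.20613.

[KLN] R. Kessar, M. Linckelmann, G. Navarro, A characterisation of nilpotent blocks, arXiv:1402.5871.

[KM1] R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, *Ann. of Math.* 178 (2013).

[KM2] R. Kessar, G. Malle, Jordan correspondence and block distribution of characters, arXiv:2311.13510.

[KP] B. Külshammer, L. Puig, Extensions of nilpotent blocks, *Invent. Math.* 102 (1990).

[La] P. Landrock, The non-principal 2-blocks of sporadic simple groups, *Comm. Algebra* 6 (1978).

[Li] M. Linckelmann, *The Block Theory of Finite Group Algebras I, II*, Cambridge, 2018.

[Ma] A. Marcus, On equivalences between blocks of group algebras: reduction to the simple components, *J. Algebra* 184 (1996).

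[Mi] S. K. Miller, On endosplit $p$-permutation resolutions and Broué's conjecture for $p$-solvable groups, arXiv:2408.04094.

[MNST] G. Malle, G. Navarro, A. A. Schaeffer Fry, P. H. Tiep, Brauer's height zero conjecture, *Ann. of Math.* 200 (2024).

[Na] G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge, 1998.

[OT] T. Okuyama, Y. Tsushima, Local properties of $p$-block algebras of finite groups, *Osaka J. Math.* 20 (1983).

[Pu] L. Puig, The hyperfocal subalgebra of a block, *Invent. Math.* 141 (2000); see also *Blocks of Finite Groups*, Springer, 2002.

[Ru1] L. Ruhstorfer, The Alperin–McKay conjecture for the prime 2, arXiv:2204.06373.

[Ru2] L. Ruhstorfer, Derived equivalences and equivariant Jordan decomposition, arXiv:2010.04468.

[Sa] B. Sambale, *Blocks of Finite Groups and Their Invariants*, Springer, 2014.
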